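\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,enumerate,theorem}
\usepackage{a4,latexsym,parskip}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill \ensuremath{\Box}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\theoremstyle{break}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

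\begin{document}

\title{On Seshadri constants of a fixed surface in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Demailly and Ein--Lazarsfeld asked whether the Seshadri constants of all ample line bundles on a fixed smooth projective surface are bounded away from zero. We give a negative answer in every characteristic $p>0$. On suitable products of an ordinary elliptic curve and another curve, we construct ample line bundles of constant self-intersection whose Seshadri constants tend to zero uniformly at all points. So there is no lower bound even at very general points. We determine exactly which such products behave in this way. We also prove that every surface, in particular $\PP^2$, has a blow-up on which the Seshadri constants have infimum zero at each point of a dense set.
\end{abstract}

\section{Introduction}
\label{s:intro}

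The Seshadri constant of an ample line bundle $L$ at a point $\xi$ of a smooth projective variety $X$ is
\[
\eps(L,\xi)=\inf_{\Gamma\ni\xi}\frac{L\cdot\Gamma}{\mult_\xi\Gamma},
\]
where $\Gamma$ runs through the irreducible curves containing $\xi$. For complex surfaces, the basic result is the following.

\begin{Theorem}[Ein--Lazarsfeld {\cite{EL}}]\label{Thm:EL}
Let $L$ be an ample line bundle on a smooth complex projective surface $X$. Then $\eps(L,\xi)\geq 1$ for all but countably many $\xi\in X$.
\end{Theorem}

In dimension $n$, Ein, K\"uchle and Lazarsfeld \cite{EKL} obtained the bound $1/n$ at very general points. Both proofs need characteristic zero. Musta\c t\u a and Schwede \cite{MS} raised the problem of finding lower bounds at very general points in characteristic $p$.

At special points, Miranda showed that Seshadri constants can be arbitrarily small \cite[Ex.~3.1]{EL}. His construction was extended from blow-ups of $\PP^2$ to blow-ups of surfaces of Picard number one by Bauer \cite{Bauer}, and recently to blow-ups of any complex surface by Hanumanthu and Parameswaran \cite{HP}. In all these examples the surface changes as the constant decreases. Demailly \cite[Question 6.9]{Dem} and Ein--Lazarsfeld \cite{EL} asked whether this is necessary (see also \cite{Sz}). Write
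\[
\eps(X,\xi)=\inf_{L \text{ ample}}\eps(L,\xi).
\]
The question is whether $\inf_\xi\eps(X,\xi)>0$ for every fixed $X$.

For surfaces, the results known to us all point towards a positive answer. There are bounds for Picard number one \cite{Sz} and bounds involving the canonical slope of $L$ \cite{Bauer}. The bounded negativity conjecture would imply $\eps(X,\xi)>0$ at every point of a complex surface \cite{BBC}. For adjoint line bundles on surfaces, Murayama \cite{Mur} and R\"osler \cite{Ros} give absolute lower bounds in every characteristic.

We settle both problems for surfaces in positive characteristic.

\begin{Theorem}\label{Thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $E$ be an ordinary elliptic curve over $k$ which is defined over a finite field $\F_{q_0}$, and let $C$ be a smooth projective curve over $k$.

\begin{enumerate}[(a)]
\item Assume that $E^2$ is an isogeny factor of $\Jac(C)$. Then there are constants $c,d>0$ such that, for every power $q$ of $q_0$, the surface $E\times C$ carries an ample line bundle $L_q$ with
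\[
L_q^2=2d\qquad\text{and}\qquad \eps(L_q,\xi)\leq \frac{c}{\sqrt q}\quad\text{for all }\xi\in E\times C.
\]

\item If $E^2$ is not an isogeny factor of $\Jac(C)$, then $\inf_\xi\eps(E\times C,\xi)>0$.

\item In every dimension $n\geq 2$, there is a smooth projective variety $X$ over $k$ with ample canonical bundle such that $\eps(X,\xi)=0$ for all $\xi\in X$.

\item Every smooth projective surface $S$ over $k$ admits a finite sequence of point blow-ups $S'\to S$ such that the points $\eta$ with $\eps(S',\eta)=0$ are Zariski dense in $S'$.
\end{enumerate}
\end{Theorem}

The four parts appear below as Proposition \ref{Prop:a}, Proposition \ref{Prop:b}, Corollary \ref{Cor:c} and Corollary \ref{Cor:d}. The field $k$ may be uncountable. Thus (a) shows that Theorem \ref{Thm:EL} fails in characteristic $p$, even if $1$ is replaced by a constant depending on $X$ and $L^2$. The same is true for the Frobenius--Seshadri constants of \cite{MS}, since these never exceed the usual ones. Our constructions use Frobenius, and they do not decide the question for complex surfaces.

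An upper bound for a Seshadri constant needs two ingredients: a very singular divisor, and an ample class which has small degree on it. Section \ref{s:classes} describes ample classes on $E\times C$. Section \ref{s:mult} produces the divisors. We start from a map $E\times C\to E^2$ whose image is a curve and add a term that factors through Frobenius. This makes the map dominant without changing it on a large infinitesimal neighbourhood of a given point. In Section \ref{s:counter} we match the two ingredients, using that Frobenius and Verschiebung of an ordinary elliptic curve are coprime. Section \ref{s:converse} proves the converse (b). Sections \ref{s:negative} and \ref{s:rational} apply the same divisors to quotients of $E\times C$ and lead to (d).

\section{Ample classes on $E\times C$}
\label{s:classes}

All varieties are over $k$, and $\equiv$ between divisors denotes numerical equivalence. Let $E$ and $C$ be as in Theorem \ref{Thm:main}, and put $X=E\times C$. We write points of $X$ as $(x,y)$. The ring $\OO=\End(E)$ is an order in an imaginary quadratic field. We view it as a lattice in $\C$, so that $\deg\alpha=|\alpha|^2$ and $\bar\alpha$ is the dual of $\alpha$.

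Let $H=\Hom(\Jac(C),E)$, identified with the group of morphisms $C\to E$ which send a fixed base point to $0$. The degree is a positive definite quadratic form on $H$. Let $\langle\;,\;\rangle$ be the symmetric bilinear form with $\langle g,g\rangle=\deg g$. From $\deg(\alpha g)=|\alpha|^2\deg g$ one obtains
\begin{equation}\label{eq:adj}
\langle\alpha g,h\rangle=\langle g,\bar\alpha h\rangle,\qquad 2\langle\alpha g,g\rangle=\Tr(\alpha)\deg g.
\end{equation}

For $\alpha\in\OO$ and $g\in H$, we denote by $\alpha x+g$ the morphism $X\to E$, $(x,y)\mapsto\alpha(x)+g(y)$. For any morphism $\ell:X\to E$, let $F_\ell$ be the pull-back of the divisor class of the origin. Thus $F_x$ is the class of $\{0\}\times C$. Let $e$ be the class of a fibre $E\times\{y\}$. Then $F_g\equiv(\deg g)\,e$ for $g\in H$.

\begin{Lemma}\label{Lem:int}
Let $\ell=\alpha x+g$ and $\ell'=\alpha'x+g'$ with $\alpha\neq0$. Then
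\[
e\cdot F_{\ell'}=|\alpha'|^2,\qquad F_\ell\cdot F_{\ell'}=\deg(\alpha g'-\alpha' g).
\]
\end{Lemma}

\emph{Proof:} The first formula is clear. The number $F_\ell\cdot F_{\ell'}$ is the degree of $(\ell,\ell'):X\to E^2$. Compose this map with the isogeny $(x_1,x_2)\mapsto(x_1,\alpha x_2-\alpha'x_1)$, which has degree $|\alpha|^2$. Since $\OO$ is commutative, the composite is $(\alpha x+g,\ \alpha g'-\alpha'g)$. Its degree is $|\alpha|^2\deg(\alpha g'-\alpha'g)$. \qed

The next lemma gives ample classes of small self-intersection and large degree, much as in Koll\'ar's example on the square of an elliptic curve \cite[Ex.~1.5.7]{Laz}.

\begin{Lemma}\label{Lem:ample}
Let $a,d$ be positive integers and $b\in H$. Assume that $a$ divides $\deg b+d$. Then there is an ample line bundle $L$ on $X$ with $L^2=2d$ such that, for all $\alpha\in\OO$ and $g\in H$,
\begin{equation}\label{eq:LF}
a\,(L\cdot F_{\alpha x+g})=\deg(ag-\alpha b)+d\,|\alpha|^2.
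\end{equation}
\end{Lemma}

\emph{Proof:} By the theorem of the cube \cite[\S 6]{Mum}, $F_\ell$ is a quadratic function of $\ell$. Hence $\delta(b)=F_{x+b}-F_x-F_b$ is additive in $b$, and
\[
F_{ax+b}+d\,e\equiv a^2F_x+a\,\delta(b)+(\deg b+d)\,e.
\]
By assumption, the right-hand side equals $aL$ for an integral class $L$. The left-hand side is the pull-back of the ample class $F_x+d\,e$ under the finite map $(x,y)\mapsto(ax+b(y),y)$, which has degree $a^2$. So $L$ is ample and $L^2=(F_x+d\,e)^2=2d$. Formula (\ref{eq:LF}) follows from Lemma \ref{Lem:int}. \qed

\section{Divisors of high multiplicity}
\label{s:mult}

If $D$ is an effective divisor through a point $\xi$ of a smooth surface and $L$ is ample, then summing over the components of $D$ gives
\begin{equation}\label{eq:D}
\eps(L,\xi)\leq \frac{L\cdot D}{\mult_\xi D}.
\end{equation}
All our divisors come from the following lemma. It does not require $E$ to be ordinary.

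\begin{Lemma}\label{Lem:mult}
Let $E$ be any elliptic curve defined over $\F_q$. Let $\pi$ be its Frobenius endomorphism of degree $q$, acting diagonally on $E^2$. Let $\Phi_0,\Psi:X\to E^2$ be morphisms from a smooth surface, and let $D_0$ be an effective divisor on $E^2$ containing $\Phi_0(X)$. Assume that
\[
\Phi=\Phi_0+\pi\circ\Psi
\]
is dominant. Then $\mult_\xi\Phi^*D_0\geq q$ at every point $\xi$ with $\Psi(\xi)=0$.
\end{Lemma}

\emph{Proof:} Let $T=\Spec(\OO_{X,\xi}/\mm_\xi^q)$. The maximal ideal $\mm_0$ of the origin of $E^2$ satisfies $\pi^*\mm_0\subset\mm_0^q$. Therefore $\pi\circ\Psi$ restricts to the zero map on $T$, and $\Phi|_T=\Phi_0|_T$. As $X$ is reduced, $\Phi_0$ factors through the subscheme $D_0$. So the pull-back under $\Phi$ of a local equation of $D_0$ lies in $\mm_\xi^q$. \qed

We return to the setting of Section \ref{s:classes}. Fix non-zero $f_1,f_2\in H$. Choose an effective divisor $D_0$ on $E^2$ which contains the image of $(f_1,f_2):C\to E^2$ and satisfies
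\begin{equation}\label{eq:N}
D_0\equiv N\,(\{0\}\times E+E\times\{0\})
\end{equation}
for some integer $N$. This is possible because the class in brackets is ample. Note that $N$ does not depend on $q$.

\begin{Corollary}\label{Cor:bound}
Let $q$ be a power of $q_0$, with Frobenius endomorphism $\pi\in\OO$. For $\beta\in\pi\OO$, put
\begin{equation}\label{eq:ell}
\ell_1=\pi x+f_1,\qquad \ell_2=\beta\ell_1+f_2.
\end{equation}
Then, for every ample $L$ and every $\xi\in X$,
\[
\eps(L,\xi)\leq \frac Nq\; L\cdot(F_{\ell_1}+F_{\ell_2}).
\]
\end{Corollary}

\emph{Proof:} Write $\beta=\pi\beta'$. Let $\Phi_0=(f_1,f_2)$, and let $\Psi$ be the translate of $(x,\beta'\ell_1)$ which vanishes at $\xi$. Then $\Phi=\Phi_0+\pi\circ\Psi$ is a translate of $(\ell_1,\ell_2)$. By Lemma \ref{Lem:int} it has degree $q\deg f_2>0$. The divisor $\Phi^*D_0\equiv N(F_{\ell_1}+F_{\ell_2})$ has multiplicity at least $q$ at $\xi$ by Lemma \ref{Lem:mult}. Now apply (\ref{eq:D}). \qed

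The choice $\beta=0$ yields nothing. In that case $F_{\ell_2}$ is a multiple of $e$, and $\Phi^*D_0$ contains $q$ times the curve $\{x\}\times C$ through $\xi$. The point is that $\beta$ can be varied without changing the self-intersection of $\Phi^*D_0$ or the bound on its multiplicity. We shall choose $\beta$ and $L$ together.

\section{Counterexamples at every point}
\label{s:counter}

Assume that $E^2$ is an isogeny factor of $\Jac(C)$. Equivalently, $H\otimes\Q$ has dimension at least two over $\OO\otimes\Q$. By (\ref{eq:adj}), the orthogonal complement of an $\OO$-submodule of $H$ is again an $\OO$-submodule. So we can fix non-zero $f_1,f_2\in H$ with $\OO f_1\perp\OO f_2$. With $d_i=\deg f_i$, this means that
\[
\deg(\alpha_1f_1+\alpha_2f_2)=d_1|\alpha_1|^2+d_2|\alpha_2|^2\qquad(\alpha_1,\alpha_2\in\OO).
\]
Let $R$ be the covering radius of $\OO$, so that every complex number is within distance $R$ of an element of $\OO$.

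\begin{Lemma}\label{Lem:key}
Let $q$ be a power of $q_0$. Let $s$ be a positive integer and $u=1+d_1d_2s^2$. Then there are $\beta\in\pi\OO$ and an ample line bundle $L$ with $L^2=2d_1$ such that the maps (\ref{eq:ell}) satisfy
\[
L\cdot F_{\ell_1}=d_1u,\qquad L\cdot F_{\ell_2}\leq (d_2+d_1d_2^2R^2)\,u+\frac{d_2\,q}u.
\]
\end{Lemma}

\emph{Proof:} We first construct a family of line bundles depending on a parameter $\theta$, then compute the two degrees, and finally choose $\theta$ and $\beta$.

\emph{Step 1: The line bundles}

Let $\theta\in s+u\OO$. Then $|\theta|^2$ is congruent to $s^2$ modulo $u$, so
\begin{equation}\label{eq:m}
m=\frac{1+d_1d_2|\theta|^2}{u}
\end{equation}
is a positive integer. Put
\[
a=u+mq,\qquad b=m\bar\pi f_1+d_1\theta f_2.
\]
Using $\pi\bar\pi=q$, we find
\[
\deg b+d_1=d_1m^2q+d_1(1+d_1d_2|\theta|^2)=d_1m\,a.
\]
Thus Lemma \ref{Lem:ample} applies with $d=d_1$. It gives an ample $L$ with $L^2=2d_1$.

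\emph{Step 2: The degrees}

Let $g_1=af_1-\pi b=uf_1-d_1\pi\theta f_2$. By (\ref{eq:LF}) and (\ref{eq:m}),
\[
a\,(L\cdot F_{\ell_1})=\deg g_1+d_1q=d_1u^2+d_1q\,(1+d_1d_2|\theta|^2)=d_1u\,a.
\]
This proves the first formula. For $\ell_2=\beta\pi x+(\beta f_1+f_2)$, equations (\ref{eq:LF}) and (\ref{eq:adj}) give
\begin{align*}
a\,(L\cdot F_{\ell_2})&=\deg(\beta g_1+af_2)+d_1q\,|\beta|^2\\
&=|\beta|^2(\deg g_1+d_1q)+d_2a^2-a\,d_1d_2\Tr(\beta\pi\theta).
\end{align*}
We divide by $a$ and insert $a=u+q\,(1+d_1d_2|\theta|^2)/u$. Completing the square, we obtain
\begin{align}
L\cdot F_{\ell_2}&=d_1u\,|\beta|^2+d_2a-d_1d_2\Tr(\beta\pi\theta)\nonumber\\
&=d_2u+\frac{d_2\,q}{u}+\frac{d_1}{u}\,\bigl|u\beta-d_2\bar\pi\bar\theta\bigr|^2.\label{eq:square}
\end{align}

\emph{Step 3: The choice of $\beta$ and $\theta$}

Since $E$ is ordinary, the integers $\pi+\bar\pi$ and $q=\pi\bar\pi$ are coprime. Hence
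\[
\pi\OO+\bar\pi\OO=\OO.
\]
Pick $\lambda\in\OO$ with $|\lambda-s\bar\pi/u|\leq R$, and write $\lambda=\pi\lambda_1-\bar\pi\lambda_2$ with $\lambda_1,\lambda_2\in\OO$. Set
\[
\beta=d_2\pi\lambda_1,\qquad\theta=s+u\bar\lambda_2.
\]
Then $u\beta-d_2\bar\pi\bar\theta=d_2(u\lambda-s\bar\pi)$ has absolute value at most $d_2uR$. Together with (\ref{eq:square}), this proves the lemma. \qed

\begin{Proposition}[Thm.~{\ref{Thm:main} (a)}]\label{Prop:a}
There is a constant $c$ such that, for every power $q$ of $q_0$, some ample line bundle $L_q$ on $X$ satisfies $L_q^2=2d_1$ and $\eps(L_q,\xi)\leq c/\sqrt q$ for all $\xi\in X$.
\end{Proposition}

\emph{Proof:} By Corollary \ref{Cor:bound}, the line bundle of Lemma \ref{Lem:key} satisfies
\begin{equation}\label{eq:final}
\eps(L,\xi)\leq N\left((d_1+d_2+d_1d_2^2R^2)\,\frac uq+\frac{d_2}u\right)
\end{equation}
at every point. Take $s=\lceil q^{1/4}\rceil$. Then $\sqrt q\leq u\leq 5d_1d_2\sqrt q$, and the claim follows. \qed

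\begin{Example}\label{Ex:Fermat}
Let $p$ be odd and $i^2=-1$. Consider the smooth projective curves
\[
C:\;z^4=t^4+1,\qquad E:\;W^2=Z^4-1,
\]
where $E$ has origin $(Z,W)=(0,i)$. There are two maps $C\to E$ of degree two,
\[
f_1=(z,\,t^2),\qquad f_2=(z/t,\,1/t^2).
\]
Together they map $C$ birationally onto a curve $C_0\subset E^2$. The involution $t\mapsto-t$ fixes $f_1$ and sends $f_2$ to $-f_2$. It follows that $\End(E)f_1\perp\End(E)f_2$. It also follows that $C_0$ is invariant under $(1,-1)$, so that $D_0=C_0$ satisfies (\ref{eq:N}) with $N=2$.

If $p\equiv1\bmod 4$, then $E$ is ordinary and defined over $\F_p$, with $\OO=\Z[i]$ and $R^2=\frac12$. The line bundles have $L^2=4$, and (\ref{eq:final}) reads
\[
\eps(L,\xi)\leq\frac{16\,u}q+\frac4u,\qquad u=1+4s^2.
\]
For $q=5^4$ and $s=2$, this already gives $\eps(L,\xi)<0.68$ at every point.
\end{Example}

\begin{Corollary}[Thm.~{\ref{Thm:main} (c)}]\label{Cor:c}
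For every $p$ there is a curve $C$ of genus at least two such that $\eps(C^n,\xi)=0$ for all $n\geq2$ and all $\xi\in C^n$.
\end{Corollary}

\emph{Proof:} Let $E$ be an ordinary elliptic curve over $\bar\F_p$, and let $C$ be a smooth hyperplane section of $E^2$. As $C$ lies in no fibre of a non-zero homomorphism $E^2\to E$, the two projections are linearly independent over $\OO$ modulo constants. Hence Proposition \ref{Prop:a} applies to $E\times C$.

Either projection gives a finite map $h:C\times C\to E\times C$. For a curve $\Gamma$ through $h(\xi)$ we have $\mult_\xi h^*\Gamma\geq\mult_{h(\xi)}\Gamma$. So (\ref{eq:D}) yields
\[
\eps(h^*L_q,\xi)\leq(\deg h)\,\eps(L_q,h(\xi)).
\]
This settles $n=2$. For $n>2$, take the exterior product of $h^*L_q$ with an ample line bundle on $C^{n-2}$, and use the curves in the fibre $C\times C$ through the given point. \qed

\section{Products with a lower bound}
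\label{s:converse}

The construction used two independent maps from $C$ to $E$. We now show that this hypothesis cannot be weakened.

\begin{Proposition}[Thm.~{\ref{Thm:main} (b)}]\label{Prop:b}
Assume that $H\otimes\Q$ has dimension at most one over $\OO\otimes\Q$. Then there is an integer $r\geq1$ such that $\eps(L,\xi)\geq 1/r$ for all ample $L$ on $X=E\times C$ and all $\xi\in X$.
\end{Proposition}

\emph{Proof:} We have $\Pic(X)\cong\Pic(E)\oplus\Pic(C)\oplus H$. Thus the classes $F_x$, $e$ and $\delta(b)$, $b\in H$, generate the divisors modulo numerical equivalence. Let $\Gamma$ be an irreducible curve through $\xi$.

If $H=0$, then $L$ is a combination of $F_x$ and $e$ with positive integer coefficients. At least one of the two fibres through $\xi$ differs from $\Gamma$, so $L\cdot\Gamma\geq\mult_\xi\Gamma$.

Otherwise fix $0\neq f\in H$ and a positive multiple $r$ of $\deg f$ with $rH\subset\OO f$. Consider the finite map $h=\id\times f:X\to E^2$. The classes $F_x$, $(\deg f)\,e$ and $\delta(\alpha f)$ are pull-backs under $h$. Hence $rL\equiv h^*M$ for a line bundle $M$, which is necessarily ample.

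Let $\Gamma'\subset E^2$ be an irreducible curve with a point of multiplicity $\mu\geq2$. As $\Gamma'$ is not rational, adjunction gives $\Gamma'^2\geq\mu(\mu-1)$. Since $M^2\geq2$, the Hodge index theorem shows that $M\cdot\Gamma'\geq\mu$. This well-known inequality is trivial for $\mu=1$. Therefore
\[
r\,(L\cdot\Gamma)=M\cdot h_*\Gamma\geq\mult_{h(\xi)}h_*\Gamma\geq\mult_\xi\Gamma.
\]
For the last step, compute both multiplicities on the normalisation of $\Gamma$ and use $h^*\mm_{h(\xi)}\subset\mm_\xi$. \qed

\section{Negative curves of high multiplicity}
\label{s:negative}

The line bundles $L_q$ do not stay ample on a blow-up. For part (d), we therefore use a criterion in terms of negative curves. Call a point $\eta$ of a smooth projective surface $Y$ \emph{special} if there are irreducible curves $\Gamma_n\ni\eta$ and divisors $M_n$ with
\[
\Gamma_n^2<0,\qquad M_n\cdot\Gamma_n>0,\qquad \frac{M_n\cdot\Gamma_n}{\mult_\eta\Gamma_n}\longrightarrow0.
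\]
The $M_n$ need not be ample. The first part of the next lemma is a variant of Miranda's argument.

\begin{Lemma}\label{Lem:special}
Let $\eta\in Y$ be special.
\begin{enumerate}[(i)]
\item We have $\eps(Y,\eta)=0$.
\item Let $h:Y'\to Y$ be a surjective morphism of smooth projective surfaces. If $h^{-1}(\eta)$ is finite, then all its points are special.
\end{enumerate}
\end{Lemma}

\emph{Proof:} Write $\Gamma=\Gamma_n$ and $M=M_n$.

(i) Let $A$ be ample, and put
\[
L=M+j\,\bigl(-(\Gamma^2)A+(A\cdot\Gamma)\,\Gamma\bigr).
\]
Then $L\cdot\Gamma=M\cdot\Gamma>0$. For large $j$, the divisor $L$ is the sum of an ample divisor and a positive multiple of $\Gamma$. Hence it has positive degree on every curve, and $L^2>0$. By the Nakai--Moishezon criterion, $L$ is ample. Moreover $\eps(L,\eta)\leq M\cdot\Gamma/\mult_\eta\Gamma$.

(ii) Let $h(\eta')=\eta$. No curve through $\eta'$ is contracted by $h$. The divisor $h^*\Gamma$ has at most $\deg h$ components that dominate $\Gamma$, counted with multiplicity. So one of them, say $\Gamma'$, satisfies
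\[
\mult_{\eta'}\Gamma'\geq\frac{\mult_\eta\Gamma}{\deg h}.
\]
From $h^*\Gamma\cdot\Gamma'=\Gamma\cdot h_*\Gamma'<0$ we deduce $\Gamma'^2<0$. Finally, $0<h^*M\cdot\Gamma'\leq(\deg h)\,M\cdot\Gamma$. \qed

Cheng and van Dobben de Bruyn \cite{CD} found curves of unbounded negativity on rational surfaces, related to graphs of Frobenius. Their curves are smooth, whereas we need unbounded multiplicity at a fixed point. We shall arrange that the divisors of Lemma \ref{Lem:mult} have two prescribed points of high multiplicity. Blowing up the first makes them negative, and the second becomes special. From now on $E$ is allowed to be supersingular.

\begin{Proposition}\label{Prop:quot}
Assume that the following data are defined over $\bar\F_p$:
\begin{itemize}
\item an elliptic curve $E$ and a smooth projective curve $C$ of genus at least two;
\item a finite group $G$ acting faithfully on $C$, and faithfully on $E$ by group automorphisms;
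\item $G$-equivariant maps $f_1,f_2:C\to E$ of degree two such that $(f_1,f_2)$ maps $C$ birationally onto a curve $C_0\subset E^2$.
\end{itemize}
Then $(E\times C)/G$ has a smooth projective model $Y$ over $k$ whose special points are Zariski dense.
\end{Proposition}

\emph{Proof:} Let $X=E\times C$, with quotient map $\rho:X\to X/G$. Only finitely many points of $X$ have a non-trivial stabiliser, and $\rho$ is \'etale elsewhere. Since $C$ has genus at least two, $f_2$ is separable and $C_0^2>0$.

Fix $y_1\in C(\bar\F_p)$ with trivial stabiliser such that $f_2$ is unramified at $y_1$ and $C_0$ is smooth at the image of $y_1$. Put $\xi_1=(0,y_1)$. Let $Y$ be obtained from the minimal resolution of $X/G$ by blowing up $\rho(\xi_1)$.

Let $y_2\in C(\bar\F_p)\setminus Gy_1$ be any point with trivial stabiliser, and put $\xi_2=(0,y_2)$. We claim that $\rho(\xi_2)$, viewed as a point of $Y$, is special.

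All points of $E(\bar\F_p)$ are torsion, so there is an integer $n\geq1$ with $nf_1(y_1)=nf_1(y_2)=0$. Let $q$ run through large powers of $p$ such that $E$ and its $G$-action are defined over $\F_q$. The Frobenius endomorphism $\pi$ then commutes with $G$. Put
\[
\ell_1=\pi x+f_1,\qquad\Phi=(\ell_1,\ nq\,\ell_1+f_2),\qquad D=\Phi^*C_0.
\]
The map $\Phi$ is $G$-equivariant, so $D$ is $G$-invariant. We have $\Phi=\gamma\circ(\id\times f_2)\circ\psi$, where
\[
\psi(x,y)=(\pi x+f_1(y),\,y),\qquad\gamma(x_1,x_2)=(x_1,\ x_2+nq\,x_1).
\]
Here $\psi:X\to X$ is a finite bijection of degree $q$, and $\gamma$ is an automorphism of $E^2$. In particular, $D^2=2q\,C_0^2$.

\emph{Step 1: The support of $D$ is irreducible}

Let $f_2'=f_2-nq\,f_1$. Then $\gamma^{-1}(C_0)$ is the image of $(f_1,f_2')$. Its preimage under $\id\times f_2$ is therefore an image of the fibre product
\[
\{(y',y)\in C\times C;\ f_2'(y')=f_2(y)\}.
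\]
Since $\psi$ is a homeomorphism, it suffices to show that this fibre product is irreducible. It is finite and flat of degree two over the first factor. If it were reducible, there would be a morphism $\sigma:C\to C$ with $f_2'=f_2\circ\sigma$.

The maps $f_2'$ and $f_2$ pull back an invariant differential to the same form, so $f_2'$ is separable. Then $\sigma$ is separable and non-constant, hence an automorphism by the Hurwitz formula. This forces $\deg f_2'=2$, which is false for large $q$. Thus $D=\mu\Gamma$ for a $G$-invariant irreducible curve $\Gamma$ and an integer $\mu\geq1$.

\emph{Step 2: Multiplicities}

We have $\Phi=(f_1,f_2)+\pi\circ\Psi$ with $\Psi=(x,\,n\bar\pi\ell_1)$, where $\bar\pi$ is the dual isogeny. By the choice of $n$, the map $\Psi$ vanishes at $\xi_1$ and $\xi_2$. So $D$ has multiplicity at least $q$ at both points by Lemma \ref{Lem:mult}.

At $\xi_1$ equality holds. Indeed, let $T_1,T_2$ be local parameters of the two factors of $E^2$ at $\Phi(\xi_1)=(f_1(y_1),f_2(y_1))$. By the choice of $y_1$, the curve $C_0$ has a formal equation $T_1=\varphi(T_2)$ there, with $\varphi(0)=0$. On $E\times\{y_1\}$ we have
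\[
\Phi(x,y_1)=\Phi(\xi_1)+(\pi x,\ nq\,\pi x).
\]
So $T_1$ vanishes to order $q$ at $x=0$, and $T_2$ to order at least $q^2$. Hence $D$ meets $E\times\{y_1\}$ with multiplicity exactly $q$ at $\xi_1$. In summary,
\begin{equation}\label{eq:mults}
\mult_{\xi_1}\Gamma=q/\mu,\qquad\mult_{\xi_2}\Gamma\geq q/\mu.
\end{equation}

\emph{Step 3: A congruence}

The restriction of $\Phi$ to $F_x=\{0\}\times C$ is $\gamma\circ(f_1,f_2)$. Thus $D\cdot F_x=\gamma^*C_0\cdot C_0$. As $\gamma-1$ is divisible by $q$ in $\End(E^2)$, the theorem of the cube shows that the numerical class of $\gamma^*C_0-C_0$ is divisible by $q$. Consequently
\begin{equation}\label{eq:gcd}
\kappa:=\gcd(q,\,D\cdot F_x)=\gcd(q,\,C_0^2)\leq C_0^2.
\end{equation}

\emph{Step 4: Passage to $Y$}

Let $\widetilde\Gamma\subset Y$ be the strict transform of the curve $\rho(\Gamma)$. Since $\rho$ is \'etale in codimension one, we have $\Gamma=\rho^*\rho(\Gamma)$. So $\rho(\Gamma)$ has self-intersection $\Gamma^2/|G|$ on the $\Q$-factorial surface $X/G$. Passing to the strict transform on a resolution cannot increase this number, because the exceptional locus is negative definite. Hence (\ref{eq:mults}) gives, for large $q$,
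\[
\widetilde\Gamma^2\leq\frac1{\mu^2}\left(\frac{2q\,C_0^2}{|G|}-q^2\right)<0.
\]
The exceptional curve above $\rho(\xi_1)$ has degree $q/\mu$ on $\widetilde\Gamma$. A fibre of $Y\to E/G$ has degree $\Gamma\cdot F_x=(D\cdot F_x)/\mu$ on $\widetilde\Gamma$, since $\Gamma\to\rho(\Gamma)$ and $E\to E/G$ both have degree $|G|$. Some integral combination $M$ of these two divisors therefore satisfies $M\cdot\widetilde\Gamma=\kappa/\mu$. By (\ref{eq:mults}) and (\ref{eq:gcd}),
\[
0<\frac{M\cdot\widetilde\Gamma}{\mult_{\rho(\xi_2)}\widetilde\Gamma}\leq\frac{C_0^2}q.
\]
Letting $q$ grow proves the claim.

\emph{Step 5: Density}

The surface $Y$ does not depend on $y_2$, for which there are infinitely many choices. So the closure of the set of special points contains the curve on $Y$ corresponding to $\{0\}\times C$.

Let $n_1$ be the order of $f_1(y_1)$. The automorphism $(x,y)\mapsto(x+n_1f_1(y),y)$ of $X$ commutes with $G$ and fixes $\xi_1$. Hence it induces an automorphism of $Y$, which preserves the set of special points. The closure of this set thus contains the curves corresponding to $x=jn_1f_1(y)$ for all $j\in\Z$. There are infinitely many of these, so the closure is $Y$. \qed

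\section{Rational surfaces}
\label{s:rational}

It remains to find data as in Proposition \ref{Prop:quot} with rational quotient. Characteristic $2$ needs its own example.

\begin{Example}[Odd characteristic]\label{Ex:odd}
Take $E,C,f_1,f_2$ from Example \ref{Ex:Fermat}, for any odd $p$. Let $G=\Z/4\Z$ act by $z\mapsto iz$ on $C$ and by $Z\mapsto iZ$ on $E$. Then $f_1$ and $f_2$ are equivariant. The field of invariants of $k(E\times C)$ is generated by $W$, $r_1=Z/z$ and $r_2=tZ/z$, subject to
\[
W^2=r_1^4+r_2^4-1.
\]
This is a double plane branched along a smooth quartic, that is, a del Pezzo surface of degree two.
\end{Example}

\begin{Example}[Characteristic 2]\label{Ex:2}
Let $p=2$, and consider
\[
C:\;w^2+w=t^5,\qquad E:\;W^2+W=Z^3.
\]
The curve $C$ has genus two. Let $G=\Z/2\Z$ act by $w\mapsto w+1$ and $W\mapsto W+1$. Choose $c\in\bar\F_2$ with $c^8+c^4+c^2+c=1$. Modulo polynomials of the form $h^2+h$, the polynomial $(t^2+t+c)^3+t^5$ is congruent to
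\[
(1+c^{1/4}+c^{1/2}+c+c^2)\,t=0.
\]
So it equals $h^2+h$ for some $h\in\bar\F_2[t]$. With a primitive fifth root of unity $\zeta$, we obtain equivariant maps of degree two,
\[
f_2(t,w)=(t^2+t+c,\ w+h(t)),\qquad f_1(t,w)=f_2(\zeta t,w).
\]
Their coordinates generate $k(t,w)$, since $t$ is a linear combination of $t^2+t$ and $\zeta^2t^2+\zeta t$. The field of invariants of $k(E\times C)$ is generated by $Z$, $t$ and $r=W+w$, subject to
\[
r^2+r=Z^3+t^5.
\]
The closure of this surface in $\PP(1,1,2,3)$ is a smooth sextic, that is, a del Pezzo surface of degree one.
\end{Example}

\begin{Corollary}[Thm.~{\ref{Thm:main} (d)}]\label{Cor:d}
Let $S$ be a smooth projective surface over $k$. There is a finite sequence of point blow-ups $S'\to S$ such that $\eps(S',\eta)=0$ for a Zariski dense set of points $\eta\in S'$.
\end{Corollary}

\emph{Proof:} Del Pezzo surfaces over $k$ are rational. Hence Proposition \ref{Prop:quot}, applied to Example \ref{Ex:odd} or \ref{Ex:2}, gives a rational surface $Y$ with a dense set of special points. A finite map $S\to\PP^2$ induces a dominant rational map from $S$ to $Y$. After finitely many point blow-ups, this becomes a surjective morphism $h:S'\to Y$. All but finitely many fibres of $h$ are finite. By Lemma \ref{Lem:special} (ii), the special points are dense in $S'$, and Lemma \ref{Lem:special} (i) completes the proof. \qed

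\end{document}
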